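\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\sB}{\mathcal B}
\newcommand{\sG}{\mathcal G}
\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sS}{\mathcal S}
\newcommand{\sU}{\mathcal U}
\newcommand{\sW}{\mathcal W}
\newcommand{\sY}{\mathcal Y}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\V}{\mathbb V}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[The algebra of conformal blocks]{The algebra of conformal blocks in arbitrary characteristic and on singular curves}
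\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple and simply connected group. We prove that: (1) the algebra of conformal blocks is finitely generated on every pointed stable curve in every characteristic, and over $\Z$ for families of smooth curves; (2) over $\C$, it is finitely generated on every curve with planar singularities if $G$ is symplectic, and on every curve with double points if $G=\SL_r$; (3) for every $G$, there is a reduced complex curve on which it is not finitely generated.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a split simple and simply connected group with a Borel subgroup $B$. A \emph{pointed curve} $X=(C,x_1,\dots,x_n)$ is a connected reduced projective curve with distinct smooth points. Let $\sB_X$ be the stack of $G$-bundles on $C$ with a $B$-reduction at each $x_i$. A level $\ell$ and weights $\lambda=(\lambda_1,\dots,\lambda_n)$ determine a line bundle $\sL(\ell,\lambda)$ on $\sB_X$, and we set
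\[
\V_X=\bigoplus_{\ell,\lambda}H^0(\sB_X,\sL(\ell,\lambda)).
\]
For a complex stable curve this is the \emph{algebra of conformal blocks} (see \cite{LS,BF,Ma,BG}). We keep the name for all curves and all base rings.

Zhang and Zhou proved that $\V_X$ is finitely generated when $X$ is a complex stable curve and $G$ is classical \cite[Theorem 1.2]{ZZ}. Our first result has no restriction on the characteristic or on the type.

\begin{thm}[=Theorem \ref{main}]\label{intro1}
Let $G$ be of any type.
\begin{enumerate}
\item Let $X$ be a seminormal pointed curve, for example a stable one, over an algebraically closed field of any characteristic. Then $\V_X$ is finitely generated.
\item Let $\Lambda$ be a regular domain of finite type over $\Z$ or over a field, and let $X$ be a smooth pointed curve over $\Lambda$ with $n\ge1$. Then $\V_X$ is a finitely generated $\Lambda$-algebra.
\end{enumerate}
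\end{thm}

Over $\C$, type $A$ is due to Belkale and Gibney \cite{BG} for $n=0$ and to Moon and Yoo \cite{MY} in general. Wilson \cite{Wi} treated types $A$ and $C$ for $n=0$. The proofs in \cite{MY,ZZ} use the minimal model program and the factorization theorem, both in characteristic zero. In positive characteristic, moduli spaces of semistable bundles are constructed in \cite{GLSS,He1}, and in \cite{HS} for admissible parabolic weights. Finite generation requires all weights in the closed alcove at once.

We prove directly that $\V_X$ is integral over a finitely generated algebra of invariants. The singularities of the moduli spaces play no role, so the argument also applies to curves that are far from nodal.

\begin{thm}[=Theorem \ref{planar}]\label{intro2}
Let $X$ be a complex pointed curve. Then $\V_X$ is finitely generated if
\begin{enumerate}
\item $G$ is symplectic and all singularities of $C$ are planar, or
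\item $G=\SL_r$ and all singularities of $C$ are double points $y^2=x^k$.
\end{enumerate}
\end{thm}

It is natural to ask whether every hypothesis on the singularities can be dropped. The answer is no.

\begin{thm}[=Theorem \ref{counter}]
For every $G$ there is a connected reduced complex projective curve $C$ such that $\bigoplus_\ell H^0(\Bun_G(C),\sL^\ell)$ is not finitely generated.
\end{thm}

We do not settle two related questions. One is whether Theorem \ref{intro1}(2) holds for families in which nodes are smoothed. The other is whether Theorem \ref{intro2}(1) holds for other groups.

Several ingredients are adapted from earlier work. The invariants in Section 3 are those of Gieseker type used in \cite{GLSS}, and the reduction to finitely many cones follows Schmitt \cite{Sc}. Optimal filtrations go back to Kempf and Behrend; see \cite{Be,HL,He2}. The modifications are those of Langton \cite{La} and Heinloth \cite{He1}. In place of iterating them, we take a maximum over a compact Berkovich spectrum. Symplectic torsion-free sheaves on nodal curves were studied by Faltings \cite{Fa1}. Our estimate for them combines a computation in the manner of Panyushev \cite{Pa} with the relation between arcs and discrepancies, as in \cite{Mu}. The counterexample rests on Nagata's theorem \cite{Na}.

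Section 2 contains the preliminaries on line bundles and semistability. In Section 3 we construct sections at semistable points and modifications at unstable points. The three theorems are proved in Sections 4, 5 and 6.

\section{Preliminaries}

\subsection{Line bundles}\label{lines}
Fix a maximal torus $T\subset B$, and let $\theta$ be the highest root. We identify rational weights and coweights by the invariant form with $(\theta^\vee,\theta^\vee)=2$. The closed fundamental alcove is
\[
\mathbf A=\{\xi\in X_*(T)_{\mathbb R}\mid \xi\text{ is dominant},\ \theta(\xi)\le1\}.
\]
Fix a closed embedding $G\subset\SL(V)$ over $\Z$. Let $r$ be the rank of $V$ and $d$ its Dynkin index. Thus $\sum_\mu\mu(a)\mu(b)=d(a,b)$, where $\mu$ runs over the weights of $V$ with multiplicities.

For a smooth curve with a section, over any base, $\Bun_G$ carries a line bundle $\sL$ of level one, and
\begin{equation}\label{det}
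\sL^{d}\cong\det R\Gamma(C,E(V))^{-1}
\end{equation}
(see \cite{Fa2}). We ignore line bundles pulled back from the affine base. This is harmless, since they are globally generated and become trivial over valuation rings. For singular $C$, we let $\sL$ be the product of the pull-backs from the components of the normalization $\widetilde C$. Then \eqref{det} still holds. We define $\sL(\ell,\lambda)$ as the product of $\sL^\ell$ with the line bundles associated with the characters $-\lambda_i$ of $B$ at the $x_i$.

We use the following standard facts about $\sB=\sB_X$.
\begin{enumerate}
\item[(a)] The stack $\sB$ is smooth over the base with geometrically irreducible fibres. The map $\sB\to\Bun_G(\widetilde C)$ is smooth and of finite type.
\item[(b)] A $G$-bundle on a smooth projective curve over a strictly henselian ring is Zariski locally trivial \cite{DS}. Every $G$-torsor over the function field of a curve over an algebraically closed field is trivial.
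\item[(c)] A $G$-bundle on a smooth curve over an algebraically closed field has a $B$-reduction whose degree $\delta$ satisfies $\alpha(\delta)\ge-c$ for all simple roots $\alpha$. Here $c$ depends only on the genus $g$ \cite{Ha}. The stack of $B$-bundles of degree $\delta$ is of finite type, of dimension $(g-1)\dim B-2\rho(\delta)$. Hence $\sB$ has a quasi-compact open substack whose complement has codimension at least two.
\item[(d)] If $\sL(\ell,\lambda)$ has a nonzero section, then $\ell\ge0$ and $\lambda\in\ell\mathbf A^n$. Indeed, through every point there are Hecke lines at $x_i$ on which its degrees are $\lambda_i(\alpha^\vee)$, for $\alpha$ simple, and $\ell-\lambda_i(\theta^\vee)$.
\end{enumerate}

If $X^+$ is obtained from $X$ by adding a point, then $\V_X$ is a ring of torus invariants of $\V_{X^+}$. So we assume $n\ge1$ in Sections 2--5.

\subsection{Two settings}
We work with a normal integral stack $\sZ\supset\sB$ over a ring $\Lambda$, in one of the following settings.

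\smallskip
(I) The ring $\Lambda$ and the smooth curve $X$ are as in Theorem \ref{intro1}(2), and $G$ is arbitrary. We put $\sZ=\sB$ and $F=E(V)$.

\smallskip
(II) We have $\Lambda=\C$, the curve $X$ is arbitrary, and $G=\SL(V)$ or $\Sp(V)$. Put $a=r$ or $a=2$ respectively. Consider the stack of pairs $(F,\omega)$, where $F$ is a torsion-free sheaf of rank $r$ on each component and $\omega:\bigwedge^aF\to\sO_C$ is nondegenerate at the generic points. Take the reduced closure of $\Bun_G$ in this stack.

On the smooth locus $C^{\rm sm}$, the form $\omega$ degenerates along a relative Cartier divisor. The image of this divisor in the closure is open and misses $\Bun_G$, so it is empty. Thus $F$ comes from a $G$-bundle on $C^{\rm sm}$. We add $B$-reductions at the $x_i$ and normalize to obtain $\sZ$. Since $d=1$, formula \eqref{det} extends every $\sL(\ell,\lambda)$ to $\sZ$.

\smallskip
In Sections 3 and 4 we assume
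\begin{equation}\label{star}
\mathrm{Codim}(\sZ\setminus\sB)\ge2,
\end{equation}
which is automatic in (I). Then $\V_X=\bigoplus H^0(\sZ,\sL(\ell,\lambda))$.

Fix a relatively very ample divisor in $C^{\rm sm}$, with line bundle $\sO(1)$. Over a local ring with infinite residue field, two general sections of $\sO(1)$ give a finite flat map $q:C\to\PP^1$. The direct image by $q$ of a flat family of torsion-free sheaves is a vector bundle.

\subsection{Filtrations and semistability}
Let $\xi=(\xi_i)\in\mathbf A^n$ be rational, and choose $N>0$ with all $N\xi_i\in X_*(T)$. Put $W=V^{\oplus N}$. If $z$ is a coordinate at $x_i$, the lattice
\[
\bigoplus_{j=0}^{N-1}\bigoplus_\mu z^{-\lfloor\mu(\xi_i)+j/N\rfloor}V_\mu[[z]]\subset W((z))
\]
is stable under the Iwahori subgroup, because $0\le\alpha(\xi_i)\le1$ for all positive roots $\alpha$. These lattices define a modification $\sW$ of $F^{\oplus N}$ at the marked points. Since $\sum_j\lfloor\mu(\xi_i)+j/N\rfloor=N\mu(\xi_i)$, the line bundle $\det\sW$ is trivial on $C^{\rm sm}$. For the same reason, the determinant of the modification at $x_i$ is the character $\sum_\mu N\mu(\xi_i)\mu=Nd\xi_i$. Therefore
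\begin{equation}\label{theta}
\Theta_\xi:=\sL(Nd,Nd\xi)\cong\det R\Gamma(C,\sW(m))^{-1}\quad\text{for all }m.
\end{equation}

Let $E$ be a point of $\sZ$ over an algebraically closed field $\kappa$. Trivialize it over $\kappa(C)=\prod_\nu\kappa(C_\nu)$, where the $C_\nu$ are the components of $C_\kappa$. A \emph{filtration} of $E$ is given by a rational cocharacter $\gamma$ of $G_{\kappa(C)}$. We can write $\gamma=h\gamma_0h^{-1}$, with $h\in G(\kappa(C))$ and $\gamma_0$ a tuple of dominant rational coweights indexed by $\nu$. We call $\gamma_0$ the \emph{type} of $\gamma$, and let $|\gamma|$ be its Euclidean norm.

Let $\sW^{\ge t}\subset\sW$ consist of the sections that lie generically in the sum of the $\gamma$-weight spaces of weight at least $t$. If $t_1>\dots>t_s$ are the weights, define $\deg_\xi\gamma$ by
\begin{equation}\label{deg}
N\deg_\xi\gamma=\sum_tt\,\chi(\gr^t\sW)=\sum_{j<s}(t_j-t_{j+1})\chi(\sW^{\ge t_j})+t_s\chi(\sW).
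\end{equation}
This number is unchanged when $\sW$ is twisted by $\sO(m)$, as $\gamma$ has trace zero on each component. By taking leading terms, we regard $\gr_\gamma\sW$ as a subsheaf of $W\otimes\kappa(C)$.

\begin{defn}
The \emph{instability} of $E$ is $M_\xi(E)=\sup_{|\gamma|\le1}\deg_\xi\gamma\ge0$. We call $E$ \emph{$\xi$-semistable} if $M_\xi(E)=0$.
\end{defn}

Subdivide the cone of types into finitely many rational simplicial cones, on each of which the numbers $\mu(\gamma_{0,\nu})$ keep a fixed weak order. For fixed $h$, the degree of $h\gamma_0h^{-1}$ is linear on each cone. Let $\Xi$ be the finite set of primitive generators of these cones.

\begin{lem}\label{walls}
There is a finite rational triangulation of $\mathbf A^n$ with the following property. If $E$ is semistable for a rational point in the relative interior of a simplex, then it is semistable for every vertex of that simplex.
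\end{lem}

\begin{proof}
It suffices to test semistability on types $\gamma_0\in\Xi$. Near $x_i$, trivialize $E$ so that $hB$ is the standard reduction and the flag is $w_iB$, with $w_i$ in the Weyl group. The definition of $\sW$ gives
\begin{equation}\label{deg2}
\deg_\xi\gamma=\sum_tt\,\chi(\gr^tF)+d\sum_i(\gamma_{0,\nu(i)},w_i\xi_i),\qquad x_i\in C_{\nu(i)}.
\end{equation}
The first sum is an integer independent of $\xi$. So only finitely many affine functions of $\xi$ of this form change sign on $\mathbf A^n$. Choose a triangulation such that none of them changes sign on any simplex. If such a function is nonpositive at a relative interior point of a simplex, it is nonpositive on the whole simplex.
\end{proof}

\begin{lem}\label{instab}
Fix a rational $\xi\in\mathbf A^n$.
\begin{enumerate}
\item If $M_\xi(E)>0$, there is an integral $\gamma$ with $\deg_\xi\gamma=M_\xi(E)|\gamma|>0$.
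\item For $c\ge0$, the locus $\{M_\xi\le c\}\subset\sZ$ is open and quasi-compact.
\item Let $\gamma$ be as in \textup{(1)}. If $E'\in\sZ(\kappa)$ has a generic trivialization in which $\sW(E')=\gr_\gamma\sW(E)$, then $M_\xi(E')\le M_\xi(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
We first note that degrees do not decrease under specialization. Over a discrete valuation ring, a filtration of the generic fibre is a generic parabolic reduction. By properness it gives a filtration of the same type of the special fibre. The flat limit of each step has finite colength in the corresponding new step. Now apply \eqref{deg}.

On a quasi-compact open $\sU\subset\sZ$, the Euler characteristics of subsheaves of $\sW$ are bounded above. Hence $M_\xi\le c_1$ on $\sU$ for some $c_1$. Fix a point of $\sU$, an element $h$ and one of the cones. Suppose that $\deg_\xi/|\cdot|$ has a positive maximum on this cone. It is attained at some $\gamma_0$ in the relative interior of a face, with generators $\gamma_1,\dots,\gamma_k\in\Xi$. Scale $\gamma_0$ so that $|\gamma_0|$ equals the maximum. Then
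\[
(\gamma_0,\gamma_j)=\deg_\xi(h\gamma_jh^{-1})\in\tfrac1N\Z,\qquad|\gamma_0|\le c_1.
\]
So $\gamma_0$ lies in a finite set of rational types depending only on $\sU$. For each type the degrees are discrete and bounded above. This proves (1).

For each of these types, the steps of a filtration of positive degree have Euler characteristics bounded below as well, by \eqref{deg}. Such filtrations form a constructible subset of a flag Quot scheme of finite type over $\sU$. Indeed, the conditions are that the quotients be torsion-free and that the flag lie generically in the closed subscheme $E/P(\gamma_0)$ of the flag bundle. Thus $\{M_\xi>c\}\cap\sU$ is constructible. It is stable under specialization, hence closed.

We turn to quasi-compactness. In (I), the first sum in \eqref{deg2} equals $d(\gamma_0,\delta)$, where $\delta$ is the degree of the reduction $hB$. So $M_\xi\le c$ bounds the values of the fundamental weights on $\delta$ from above. Only finitely many $\delta$ in \S\ref{lines}(c) remain, and the locus is quasi-compact.

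In (II), write $E$ as a limit of $G$-bundles over a discrete valuation ring. Pull the family back to $\widetilde C$ and extend it over the finitely many missing points of this regular surface \cite[\S6]{CS}. We obtain a $G$-bundle $\widetilde E$ on $\widetilde C$ and an inclusion $F\subset\widetilde E(V)$ of fixed colength. The degrees of $\gamma$ for $E$ and for $\widetilde E$ differ by at most a constant times $|\gamma|$. So $\widetilde E$, and hence $F$, varies in a bounded family. This proves (2).

For (3), let $\beta$ be a filtration of $E'$. The sheaf $\sW(E')$ is stable under $\gamma(t)$. Replace $\beta$ by the limit of its translates under $\gamma(t)$ as $t\to0$. This keeps the type and does not decrease the degree. The new filtration is fixed by $\gamma$, so it is defined by a cocharacter $\beta$ commuting with $\gamma$. For small rational $\epsilon>0$, the graded pieces of $\gamma+\epsilon\beta$ on $\sW(E)$ are those of $\beta$ on the summands of $\gr_\gamma\sW(E)$. Hence
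\[
\deg_\xi^E\gamma+\epsilon\deg_\xi^{E'}\beta=\deg^E_\xi(\gamma+\epsilon\beta)\le M_\xi(E)(|\gamma|+\epsilon|\beta|).
\]
It follows that $\deg_\xi^{E'}\beta\le M_\xi(E)|\beta|$.
\end{proof}

\section{Sections and modifications}

Fix a rational point $\xi\in\mathbf A^n$. It may lie on the boundary.

\subsection{Sections at semistable points}

\begin{prop}\label{sections}
If $E\in\sZ(\kappa)$ is $\xi$-semistable, then a positive power of $\Theta_\xi$ has a section on $\sZ$ that does not vanish at $E$.
\end{prop}

Put $\varrho=Nr$. The quotient by $G$ of the scheme of bases of $W$ is affine and of finite type over $\Z$ \cite[\S6]{CS}. Choose a finite set $\mathcal F$ of $G$-invariant polynomials on $W^\varrho$, containing $\det$, which together with $\det^{-1}$ generate its coordinate ring. We take each $f\in\mathcal F$ homogeneous, of degree $\deg_jf$, in its $j$-th argument.

\begin{lem}\label{tensor}
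Let $L=\kappa(C_\nu)$. Let $e_1,\dots,e_\varrho$ be a basis of $W_L$ with integer weights $b_j$ of sum zero. Suppose that $\sum_jb_j\deg_jf\le0$ for every $f\in\mathcal F$ with $f(e_1,\dots,e_\varrho)\ne0$. Then the filtration $W^{\ge t}=\langle e_j\mid b_j\ge t\rangle$ is defined by a cocharacter of $G_L$.
\end{lem}

\begin{proof}
By assumption, the class of the basis $(u^{-b_j}e_j)_j$ modulo $G$ extends over $u=0$. Pulling back the scheme of bases gives a $\mathbb G_m$-equivariant $G$-torsor on $\mathbb A^1_L$. Its fibre at $0$ is trivial by \S\ref{lines}(b). Such a torsor is induced by a cocharacter \cite[Lemma 1.7]{He2}. So there is a cocharacter $\gamma$ of $G_L$ such that the vectors $\gamma(u)u^{-b_j}e_j$ form a basis of $W_L[u]$. This says that the two filtrations have the same Rees module.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sections}]
{\bf Step I}: We reduce to invariant theory. Let $\sU_m\subset\sZ$ be the open substack on which $H^1(\sW(m))=0$ and $\sW(m)$ is globally generated. For large $m$ it contains $E$, and its complement has codimension at least two by \S\ref{lines}(c) and \eqref{star}. On $\sU_m$ the spaces $H=H^0(\sW(m))$ form a vector bundle.

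For $f\in\mathcal F$ and $h_1,\dots,h_\varrho\in H$, the function $f(h_1,\dots,h_\varrho)$ lies in $H^0(C,\sO(D))$, where $D\subset C^{\rm sm}$ is a large divisor depending on $m$. This is clear on $\sB$, and holds on $\sZ$ by density. We obtain a section $\tau$ of
\[
\bigoplus_{f\in\mathcal F}\mathrm{Sym}^{\deg f}\big((H^\varrho)^*\big)\otimes H^0(C,\sO(D)).
\]
Suppose that $\tau(E)$ is semistable for $\SL(H)$. By geometric reductivity over $\Lambda$ \cite{Se}, some invariant polynomial over $\Lambda$ without constant term is nonzero at $\tau(E)$. We may take it homogeneous for the scalars of $\mathrm{GL}(H)$. It then defines a section of $(\det H)^{-j}=\Theta_\xi^j$ on $\sU_m$, with $j>0$, and this section extends to $\sZ$. So it suffices to show that $\tau(E)$ is semistable for large $m$.

\smallskip
{\bf Step II}: Suppose that $\tau(E)$ is unstable. By the Hilbert--Mumford criterion, $H$ has a basis $h_1,h_2,\dots$ with weights $a_1\ge a_2\ge\cdots$ of sum zero, such that
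\begin{equation}\label{HM}
f(h_{i_1},\dots,h_{i_\varrho})\ne0\quad\Longrightarrow\quad\sum_ja_{i_j}\deg_jf<0.
\end{equation}
At the generic point of each $C_\nu$, go through the $h_i$ in order and keep those independent of their predecessors. This gives a weighted basis of each $W\otimes\kappa(C_\nu)$. List all these vectors as $e_1,\dots,e_s$, with weights $b_1\ge\dots\ge b_s$. Let $\sW_j\subset\sW$ consist of the sections lying generically in the span of $e_1,\dots,e_j$. For $b'\in\mathbb R^s$, put
\[
\Phi(b')=\sum_jb'_j\big(h^0(\sW_j(m))-h^0(\sW_{j-1}(m))\big).
\]
Each $h_i$ lies in the span of the $e_j$ with $b_j\ge a_i$. Hence
\begin{equation}\label{nonneg}
\Phi(b)\ge\sum_ia_i=0.
\end{equation}

Let $\Sigma$ be the cone of weakly decreasing $b'$ that satisfy the inequalities of Lemma \ref{tensor} on each component. Write $\mathrm{tr}_\nu(b')$ for the sum of the weights belonging to $C_\nu$. Taking $f=\det$ shows that $\mathrm{tr}_\nu\le0$ on $\Sigma$. By \eqref{HM}, we have $b\in\Sigma$ and $\mathrm{tr}_\nu(b)<0$. The cone $\Sigma$ belongs to a finite list of rational polyhedral cones that does not depend on $m$. Fix finitely many integral generators for each cone in the list.

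\smallskip
{\bf Step III}: We estimate $\Phi$ on the generators. Write $q_*\sW_j=\bigoplus_k\sO(n_k)$. The $n_k$ are bounded above in terms of $E$, and
\[
h^0(\sW_j(m))=m\operatorname{rk}q_*\sW_j+\delta_j,\qquad\delta_j=\sum_k\max(n_k+1,-m).
\]
So there is a constant $c$, independent of $m$, such that $\delta_j\le c$, and either $\delta_j=\chi(\sW_j)$ or $\delta_j\le c-m$. Moreover,
\[
\Phi(b')=m\sum_\nu\deg(C_\nu)\,\mathrm{tr}_\nu(b')+\sum_{j<s}(b'_j-b'_{j+1})\delta_j+b'_s\chi(\sW).
\]
Let $b'$ be a generator of $\Sigma$, and let $m$ be large. If some $\mathrm{tr}_\nu(b')$ is negative, then $\Phi(b')<0$. The same holds if $\delta_j\le c-m$ for some $j$ with $b'_j>b'_{j+1}$. In the remaining case, Lemma \ref{tensor} shows that $b'$ defines a filtration $\gamma$ of $E$, and $\Phi(b')=N\deg_\xi\gamma\le0$.

Now $b$ is a nonnegative combination of generators, and at least one of those that occur has a negative trace. Thus $\Phi(b)<0$, which contradicts \eqref{nonneg}.
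\end{proof}

\subsection{Modifications at unstable points}
Let $R$ be a valuation ring of rank one over $\Lambda$, with fraction field $K$, absolute value $|\cdot|$ and residue field $\kappa$. Let $\sO_\eta$ be the semilocal ring of $C_R$ at the generic points of the special fibre. A flat family $\sG$ of torsion-free sheaves satisfies
\begin{equation}\label{hartogs}
\sG=\sG_K\cap\sG_\eta.
\end{equation}
Indeed, after extending $R$ and applying $q_*$, this is the corresponding fact for $\sO_{\PP^1_R}$.

\begin{lem}\label{extend}
Let $E_K\in\sZ(K)$ be generically trivialized, and put $F=F_K\cap(V\otimes\sO_\eta)$. Suppose that $F$ is finitely presented, as it is when $R$ is discrete. Then $E_K$ extends to a point of $\sZ(R)$ with sheaves $F$ and $\sW=\sW_K\cap(W\otimes\sO_\eta)$.
\end{lem}

\begin{proof}
The sheaf $F$ is flat. Its special fibre embeds in $V\otimes\kappa(C)$, so it is torsion-free. On $C_R^{\rm sm}$, a reduction of $F$ to $G$ is a section of an affine morphism. We are given such a section on the generic fibre and over $\sO_\eta$, and it extends by \eqref{hartogs}. In (II), the form $\omega$ extends for the same reason. The flags and the lift to the normalization extend by properness. The formula for $\sW$ is \eqref{hartogs}.
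\end{proof}

\begin{prop}\label{modify}
Suppose that $K$ is algebraically closed. Let $E\in\sZ(R)$, and let $\gamma$ be an integral filtration of the special fibre $E_0$. If $\pi\in R$ and $|\pi|<1$ is close enough to $1$, there is $E'\in\sZ(R)$ with $E'_K=E_K$ such that
\[
\sW(E'_0)=\gr_\gamma\sW(E_0),\qquad\Theta_\xi(E')=\pi^{N\deg_\xi\gamma}\,\Theta_\xi(E).
\]
The first equality holds in suitable generic trivializations. The second is an equality of lattices in the line $\Theta_\xi(E_K)$.
\end{prop}

\begin{proof}
The bundle $E$ is trivial over $\sO_\eta$. This follows from \S\ref{lines}(b) in (I), and is clear in (II). The map $G(\sO_\eta)\to G(\kappa(C))$ is onto, as the target is generated by root subgroups. So we may choose the trivialization such that $\gamma$ takes values in $T$ on each component.

Let $\sG$ be $F$ or $\sW$, and put $\sG'=\sG_K\cap\gamma(\pi)^{-1}\sG_\eta$. The special fibre of $q_*\sG$ is filtered by subbundles. Cover $\PP^1_R$ by finitely many open sets, each meeting the special fibre, on which $q_*\sG$ has a basis $(h_i)$ whose reduction is adapted to this filtration. Let $t_i$ be the weights.

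The components of $h_i$ of weight less than $t_i$ reduce to zero. Hence, for $|\pi|$ close to $1$, the vector $\pi^{-t_i}\gamma(\pi)h_i$ lies in $\sG_\eta$ and reduces to the leading term of $h_i$. These leading terms form a local basis of $q_*\gr_\gamma\sG_0$. It follows that the $\pi^{-t_i}h_i$ form a local basis of $q_*\sG'$. Thus $\sG'$ is finitely presented, with special fibre $\gr_\gamma\sG_0$. Lemma \ref{extend} now gives $E'$.

Take $m$ with $H^1(\gr_\gamma\sW_0(m))=0$. Choose a basis $(h_i)$ of $H^0(\sW(m))$ whose reduction is adapted to the filtration, with weights $t_i$. By the same argument, the $\pi^{-t_i}h_i$ form a basis of $H^0(\sW'(m))$ for $|\pi|$ close to $1$. Since $\sum t_i=N\deg_\xi\gamma$, the last assertion follows from \eqref{theta}.
\end{proof}

\section{Finite generation in arbitrary characteristic}

\begin{thm}\label{main}
The algebra $\V_X$ is finitely generated
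\begin{enumerate}
\item for every $G$ and every seminormal pointed curve over an algebraically closed field;
\item over $\Lambda$ in setting \textup{(I)};
\item in setting \textup{(II)}, provided that \eqref{star} holds.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of \textup{(2)} and \textup{(3)}]
{\bf Step I}: We reduce to an integrality statement. Let $\Delta$ be a simplex, of any dimension, of the triangulation in Lemma \ref{walls}. Let $\V_\Delta\subset\V_X$ be the sum of the components with $\ell\ge0$ and $\lambda\in\ell\Delta$. Call $\Delta$ \emph{effective} if some nonzero section of positive level has $\lambda/\ell$ in the relative interior of $\Delta$. The vertex $0$ is effective, by Proposition \ref{sections} for the trivial bundle on $\widetilde C$. By \S\ref{lines}(d), the algebra $\V_X$ is the sum of the $\V_\Delta$ with $\Delta$ effective. So it suffices to treat one of them.

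Choose $\xi$ in the relative interior of $\Delta$ and, for a suitable $N$, a nonzero $s\in H^0(\Theta_\xi)$. Let $\xi^1,\dots,\xi^k$ be the vertices of $\Delta$. The $\xi$-semistable locus is quasi-compact by Lemma \ref{instab}. Its points are $\xi^a$-semistable for each $a$, by Lemma \ref{walls}. By Proposition \ref{sections}, a power $\Theta_a$ of $\Theta_{\xi^a}$ has finitely many global sections $s_{a,i}$ without a common zero on this locus. Put
\[
S=\Lambda[s_{a,i}]\subset\V_\Delta.
\]

The algebra $\V_X$ is the ring of functions on a torus torsor over $\sB$. So it embeds in the function field $K_0$ of a connected smooth chart of this torsor. Since $S$ is a Nagata domain, its integral closure in the finitely generated field $K_0$ is a finite $S$-module. It remains to show that $\V_\Delta$ is integral over $S$.

Suppose that a homogeneous $t\in\V_\Delta$ is not integral. After passing to a power, $t$ is a section of $\bigotimes_a\Theta_a^{m_a}$ with all $m_a\ge0$. As $S$ is noetherian, there is a discrete absolute value on $K_0$ with
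\begin{equation}\label{bad}
|S|\le1,\qquad|t|>1.
\end{equation}

\smallskip
{\bf Step II}: We find a semistable limit. After a finite extension, the tautological point of $\sB(K_0)$ is generically trivial. By Lemma \ref{extend} it extends to a point $E$ of $\sZ$ over the valuation ring. We then pass to an algebraic closure. Let $c$ be the instability of the special fibre, and put $\sU=\{M_\xi\le c\}$. By Lemma \ref{instab} there is a smooth surjection $\Spec A\to\sU$. We choose it so that generators of the group of the $\sL(\ell,\lambda)$ are trivialized on it. This gives a ring homomorphism $\V_X\to A$.

Let $\Omega$ be the set of multiplicative seminorms $\|\cdot\|:A\to[0,1]$ such that
\begin{equation}\label{ratio}
\|u\|\,|v|=\|v\|\,|u|
\end{equation}
for all homogeneous $u,v\in\V_X$ of the same degree. It is a closed subset of $[0,1]^A$, hence compact. A point of $\sU$ over the valuation ring of an algebraically closed field lifts to $\Spec A$, because that ring is strictly henselian. In particular, $E$ gives an element of $\Omega$ with $\|s\|>0$.

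Choose an element of $\Omega$ for which $\|s\|$ is maximal. It is induced by a homomorphism $A\to R$, where $R$ is the valuation ring of an algebraically closed field with a nontrivial absolute value. We claim that the corresponding point of $\sU(R)$ has $\xi$-semistable special fibre.

If not, apply Proposition \ref{modify} to a filtration $\gamma$ given by Lemma \ref{instab}(1). The new point lies in $\sU(R)$ by Lemma \ref{instab}(3), so it gives a new seminorm on $A$. The generic fibre is unchanged. Hence, on each graded piece of $\V_X$, the new seminorm is a positive multiple of the old one, and \eqref{ratio} still holds. But $\|s\|$ has been multiplied by $|\pi|^{-N\deg_\xi\gamma}>1$. This contradicts maximality and proves the claim.

\smallskip
{\bf Step III}: By the claim, for each $a$ there is an index $i(a)$ with $\|s_{a,i(a)}\|=1$. The element $u=\prod_as_{a,i(a)}^{m_a}$ of $S$ has the same degree as $t$, and $\|u\|=1$. Now \eqref{ratio} gives $|t|=\|t\|\,|u|\le1$, contrary to \eqref{bad}.
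\end{proof}

\begin{proof}[Proof of \textup{(1)}]
Let $J$ be the singular set of $C$, and let $D\subset\widetilde C$ be its preimage. Since $C$ is seminormal, a $G$-bundle on $C$ is a $G$-bundle on $\widetilde C$ together with identifications of the fibres over each point of $J$. Thus $\sB_X=[\sB'/G^J]$, where $\sB'$ classifies bundles on $\widetilde C$ with flags at the $x_i$ and trivializations at $D$.

The group $G^D$ acts rationally on $A=\bigoplus H^0(\sB',\sL(\ell,\lambda))$, by \S\ref{lines}(c). Let $U$ be the unipotent radical of $B$. Let $X_\nu$ be the components of $\widetilde C$, marked at the $x_i$ and at $D$. Then $A^{U^D}$ is the part of $\bigotimes_\nu\V_{X_\nu}$ in which all levels are equal. This is a ring of torus invariants, so it is finitely generated by (2).

In any characteristic, a commutative algebra with a rational action of a reductive group is finitely generated if its invariants under a maximal unipotent subgroup are \cite[Theorem 16.2]{Gr}. So $A$ is finitely generated. By the theorems of Nagata and Haboush, so is $\V_X=A^{G^J}$.
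\end{proof}

\begin{cor}
In cases \textup{(1)} and \textup{(3)}, suppose that $\ell>0$ and that $\sL(\ell,\lambda)$ has a nonzero section. Then $\mathrm{Proj}\bigoplus_mH^0(\sB_X,\sL(m\ell,m\lambda))$ is a normal projective variety. Only finitely many varieties arise in this way from a given $X$.
\end{cor}

\begin{proof}
The algebra $\V_X$ is normal, being the ring of functions on a smooth irreducible stack. The proof above shows that its part of degree zero is the ground field. The varieties in question are therefore projective GIT quotients of the normal affine variety $\Spec\V_X$ by a torus, and there are finitely many of these.
\end{proof}

\section{Codimension estimates on singular curves}

\begin{thm}\label{planar}
Let $X$ be a complex pointed curve. Suppose that $G=\Sp_r$ with $r$ even and $C$ has planar singularities, or that $G=\SL_r$ and $C$ has only double points. Then $\V_X$ is finitely generated.
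\end{thm}

By Theorem \ref{main}(3), it suffices to prove \eqref{star}. We do this in Propositions \ref{typeA} and \ref{typeC}. The flags play no role here. The curve $C$ is Gorenstein. If $g$ is its arithmetic genus, then $\dim\Bun_G=(g-1)\dim G$, and $\chi(F)=r(1-g)$ on $\sZ$.

\subsection{Special linear groups}

\begin{prop}\label{typeA}
If $G=\SL_r$ and $C$ has only double points, then $\sZ\setminus\sB$ has codimension at least three.
\end{prop}

\begin{proof}
At a point $y^2=x^k$, the rings between the complete local ring and its normalization are $\sO_a=\C[[x]][y/x^a]$, for $0\le a\le k/2$. By \cite{Ba}, the completion of $F$ is isomorphic to $\bigoplus_{i=1}^r\sO_{a_i}$, with $a_1\ge\dots\ge a_r$. Fix these local types. All sums below also run over the singular points.

We have $\mathrm{Hom}(\sO_a,\sO_b)=\sO_b$ for $a\le b$, and $\mathrm{Hom}(\sO_a,\sO_b)=x^{a-b}\sO_a$ for $a>b$. So the stack of sheaves of the given local types has dimension
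\[
-\chi(\mathcal End\,F)=r^2(g-1)-\sum_{i,j}\min(a_i,a_j)=r^2(g-1)-\sum_i(2i-1)a_i.
\]
The sheaf $D=(\bigwedge^rF)/\text{torsion}$ is locally isomorphic to $\sO_{a_1}$. It has degree $-e$, where $e=\sum_{i\ge2}a_i$.

Consider triples $(F,\sN,D\hookrightarrow\sN)$, with $\sN$ in the identity component of the Picard stack. For fixed $F$, they correspond to invertible subsheaves $\sN^{-1}\subset D^\vee$ of colength $e$. The tangent space of the Quot scheme at such a subsheaf has dimension $e$. On the other hand, the Picard stack has dimension $g-1$, and its identity component is $r$-divisible. So tensoring by line bundles identifies the fibres over all $\sN$. Taking $\sN=\sO_C$, we find that the pairs $(F,\omega)$ have dimension at most
\[
(r^2-1)(g-1)-\sum\Big(a_1+\sum_{i\ge2}(2i-2)a_i\Big).
\]
If $F$ is not locally free, then neither is $D$, so the inclusion $D\subset\sO_C$ forces $e>0$. Hence $a_1\ge a_2\ge1$ at some point, and the codimension is at least three.
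\end{proof}

\subsection{Symplectic groups}

Let $r$ be even, and let $U$ be a symplectic space of dimension $re$. Put $H=\Sp(U)$, and let $\mathfrak p\cong\bigwedge^2U$ be the space of self-adjoint endomorphisms of $U$.

\begin{lem}\label{orbit}
Let $O\subset\mathfrak p$ be the $H$-orbit of nilpotent elements with $r$ Jordan blocks of size $e$.
\begin{enumerate}
\item The set $\{\phi\in\mathfrak p\mid\phi^e=0\}\setminus O$ has dimension at most $\dim O-4$.
\item Let $\widehat O$ be the normalization of $\overline O$, and let $I$ be the ideal of $r\times r$ minors of $\phi^{e-1}$. Then $K_{\widehat O}$ is trivial. There is a resolution $Z\to\widehat O$ such that $I\sO_Z=\sO_Z(-D)$ for a divisor $D\le K_{Z/\widehat O}$.
\end{enumerate}
\end{lem}

\begin{proof}
There are finitely many nilpotent $H$-orbits, and each has half the dimension of its $\mathrm{GL}(U)$-orbit \cite{KR}. The latter dimension is $(re)^2-\sum_{j=1}^ek_j^2$, where $k_j=\dim(\ker\phi^j/\ker\phi^{j-1})$. The $k_j$ are even, since each $\phi^j$ defines an alternating form. If they are not all equal to $r$, then $\sum k_j^2\ge er^2+8$. This proves (1).

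Let $Z$ be the variety of pairs $(U_\bullet,\phi)$, where $U_\bullet$ is a flag with
\[
\dim U_j=rj,\qquad U_j^\perp=U_{e-j},\qquad\phi\in\mathfrak p,\qquad\phi U_j\subset U_{j-1}.
\]
It is a vector bundle over a flag variety of $H$, and it resolves $\overline O$. Its fibre is the image of $\sum_{i+j\le e}U_i\otimes U_j$ in $\bigwedge^2U$. The cotangent space of the flag variety is the image of the same sum in $\mathrm{Sym}^2U$. Comparing determinants gives
\[
K_Z=\bigotimes_{j\le e/2}\det(U_j/U_{j-1})^2.
\]
The determinant of $\phi^{e+1-2j}:U_{e+1-j}/U_{e-j}\to U_j/U_{j-1}$ is a section of the $j$-th factor. The product of these sections has no zero on $O$. By (1) it trivializes $K_{\widehat O}$, so its divisor is $K_{Z/\widehat O}$. The section with $j=1$ generates $I\sO_Z$ if $e\ge2$, and the case $e=1$ is trivial.
\end{proof}

\begin{prop}\label{typeC}
If $G=\Sp_r$ and $C$ has planar singularities, then \eqref{star} holds.
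\end{prop}

\begin{proof}
{\bf Step I}: We describe the sheaves as sections of a stack over $\PP^1$. Let $q:C\to\PP^1$ be general, of degree $e$, and put $\mathcal A=q_*\sO_C$. Since the singularities are planar, the fibres of $q$ are curvilinear. Thus, locally on $\PP^1$, we have $\mathcal A=\sO[y]/(f)$ with $f=f(z,y)$ monic in $y$.

Let $\sS\to\PP^1$ be the stack of $\mathcal A$-modules that are locally free of rank $re$ over the base and carry a perfect $\mathcal A$-valued alternating form. Compose the form with the coefficient of $y^{e-1}$, and let $\phi$ be multiplication by $y$. This gives a local presentation
\[
\sS=[\{(z,\phi)\mid\phi\in\mathfrak p,\ f(z,\phi)=0\}/H].
\]
The locally free $\mathcal A$-modules of rank $r$ form an open substack $\sS^\circ$. It is the classifying stack of the Weil restriction of $G$ along $q$, and its sections are the $G$-bundles on $C$.

Let $\sY$ be the normalization of the closure of $\sS^\circ$. On it, $\phi$ has characteristic polynomial $f^r$. So $\sY\setminus\sS^\circ$ lies over the finitely many $z$ at which $f$ has a multiple root. By Lemma \ref{orbit}(1), applied to the generalized eigenspaces of $\phi$, it has codimension at least four in these fibres. The Weil restriction acts trivially on the determinant of its Lie algebra. Hence $K_{\sY/\PP^1}$ is the pull-back of $\det(\mathfrak g\otimes\mathcal A)$, first on $\sS^\circ$ and then on all of $\sY$.

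Choose a functorial resolution $\widetilde\sY\to\sY$ that is an isomorphism over $\sS^\circ$, and such that the complement of $\sS^\circ$ in $\widetilde\sY$ is a divisor.

\smallskip
{\bf Step II}: We show that every component $D$ of this divisor has coefficient $k\ge2$ in $K_{\widetilde\sY/\sY}$. Suppose that $D$ lies over $z_0$. Write $\sY=[Y/H]$ near $z_0$, with $Y$ affine, and let $Y_0$ be the fibre. Write $f(z_0,y)=\prod_i(y-y_i)^{e_i}$, and put $f_i=f(z_0,y)/(y-y_i)$. Let $I\subset\sO_Y$ be the product of the ideals of $r\times r$ minors of the $f_i(\phi)$. It vanishes on the part of $Y_0$ outside $\sS^\circ$.

The normalization of $Y_0$ is a fibre bundle over the smooth variety of eigenspace decompositions. Its fibre is a product of varieties $\widehat O$ as in Lemma \ref{orbit}, and $I$ restricts to the product of the ideals there. Let $\Gamma$ be half the sum of two general members of $I$. By Lemma \ref{orbit}(2) and Bertini's theorem, the normalization of $Y_0$ with the pull-back of $\Gamma$ is klt.

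Both $Y$ and $Y_0$ are smooth at the points of codimension at most one in $Y_0$. So inversion of adjunction \cite[Theorem 4.9]{Ko} shows that $(Y,Y_0+\Gamma)$ is plt near $Y_0$. Therefore
\[
k-\mathrm{ord}_DY_0-\mathrm{ord}_D\Gamma>-1.
\]
Both orders are at least one, so $k\ge2$.

\smallskip
{\bf Step III}: Let $(F,\omega)$ come from a point of $\sZ$. The map $F\to F^\vee$ is injective, and both sheaves have Euler characteristic $r(1-g)$. So it is an isomorphism, and $(F,\omega)$ is a section of $\sS$ lying generically in $\sS^\circ$. By properness it lifts uniquely to a section $\sigma$ of $\widetilde\sY$, with the same automorphisms.

The section $\sigma$ lies in the smooth locus of $\widetilde\sY\to\PP^1$. Let $\mathcal T$ be the pull-back of the relative tangent complex. It is concentrated in degrees $-1$ and $0$, and $\mathcal H^0(\mathcal T)$ is torsion. Hence the obstruction space $\mathbb H^1(\PP^1,\mathcal T)$ vanishes. So the stack of sections of $\widetilde\sY$ is smooth at $\sigma$, of dimension
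\[
\chi(\mathcal T)=-e\dim G-\deg\sigma^*K_{\widetilde\sY/\PP^1}=(g-1)\dim G-\deg\sigma^*K_{\widetilde\sY/\sY}.
\]
If $F$ is not locally free, then $\sigma$ leaves $\sS^\circ$. The last degree is then at least two by Step II. Thus the pairs with $F$ not locally free have dimension at most $\dim\Bun_G-2$.
\end{proof}

\section{Failure of finite generation}

Let $p_1,\dots,p_{16}\in\C^3$ be very general vectors, and let $L$ be the kernel of the map $\C^{16}\to\C^3$ that they define. Take $32$ copies of $\PP^1$ with coordinate $z$, and let $\widetilde\sO$ be the semilocal ring at their origins. Let $C$ be the curve obtained by pinching the origins to one point with local ring
\[
\C+z(L\oplus L)+z^2\widetilde\sO\subset\widetilde\sO.
\]

\begin{thm}\label{counter}
For every $G$, the algebra $\V_C=\bigoplus_\ell H^0(\Bun_G(C),\sL^\ell)$ is not finitely generated.
\end{thm}

Let $\mathcal Q$ be the stack of $G$-bundles on $\PP^1$ with a trivialization modulo $z^2$. The locus on which the bundle is trivial is $G\backslash G(\C[z]/z^2)=\mathfrak g$. The group $G\ltimes\mathfrak g$ acts on this locus by the adjoint action and by translations. Let $e_\theta$ be a highest root vector. The following description is standard, and we recall its proof.

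\begin{lem}\label{jets}
The space $H^0(\mathcal Q,\sL^\ell)$ consists of the polynomials on $\mathfrak g$ of degree at most $\ell$ on every affine line with direction in $Ge_\theta$.
\end{lem}

\begin{proof}
The nontrivial bundles form an irreducible divisor of class $\sL$, whose generic bundle is $\sO(\theta^\vee)$ (see \cite{Fa2}). So the sections of $\sL^\ell$ are the polynomials with a pole of order at most $\ell$ along this divisor. A transversal to it at $s=\infty$ is given, in the $\SL_2$ of $\theta$, by the transition matrices
\[
\begin{pmatrix}z&1/s\\0&1/z\end{pmatrix}
=\begin{pmatrix}1&0\\s/z&1\end{pmatrix}
\begin{pmatrix}0&1/s\\-s&0\end{pmatrix}
\begin{pmatrix}1&0\\sz&1\end{pmatrix}.
\]
By this factorization, a fixed frame at $z=0$ gives a path $x+se$ in $\mathfrak g$, with $e\in Ge_\theta$. Every such path occurs as the frame varies. So the order of the pole is the largest degree in $s$ along these paths.
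\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
The stack $\Bun_G(C)$ is the quotient of $\mathcal Q^{32}$ by $G\ltimes(\mathfrak g\otimes(L\oplus L))$. Let $P_\ell\subset\C[\mathfrak g\otimes\C^3]$ consist of the polynomials of degree at most $\ell$ in all directions $e\otimes p_i$, with $e\in Ge_\theta$. It is a graded $G$-submodule, and Lemma \ref{jets} gives
\[
H^0(\Bun_G(C),\sL^\ell)=(P_\ell\otimes P_\ell)^G.
\]

Restriction of polynomials of degree $a$ to the cone $Ge_\theta\otimes\C^3$ is the projection to their $V_{a\theta}$-isotypic part. The highest weight vectors of this part are obtained from ternary forms $h$ of degree $a$, by composing with $(e_\theta,\cdot):\mathfrak g\otimes\C^3\to\C^3$. Such a vector lies in $P_\ell$ exactly when $h$ has multiplicity at least $a-\ell$ at each point $[p_i]\in\PP^2$. Let $N_{\ell,a}$ be the space of these forms. Since $G$ is linearly reductive and $V_{a\theta}$ is self-dual, restriction maps $\V_C$ onto a bigraded algebra with components
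\[
N_{\ell,a}\otimes N_{\ell,a}\otimes(V_{a\theta}\otimes V_{a\theta})^G\cong N_{\ell,a}\otimes N_{\ell,a}.
\]

By Nagata's theorem \cite{Na}, a plane curve of degree $a>0$ with multiplicity at least $m$ at $16$ very general points has $a>4m$. So every nonzero component other than the constants has $3a<4\ell$. If $\V_C$ were finitely generated, the ratios $a/\ell$ would be bounded by a number less than $4/3$. However,
\[
\binom{4m+4}{2}>16\binom{m+1}{2},
\]
so $N_{3m+2,\,4m+2}\ne0$ for every $m$. This is a contradiction.
\end{proof}

\end{document}
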